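\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\diver}{\operatorname{div}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Flatness of stable nonlocal minimal cones in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $s\in(0,\frac23]$, a stable $s$-minimal cone in $\R^4$ which is smooth away from its vertex is a half-space. For these values of $s$ it follows that minimizers of the fractional perimeter are smooth in $\R^4$, that their singular set in $\R^n$ has dimension at most $n-5$, and that entire nonlocal minimal graphs in $\R^5$ are hyperplanes. The same result excludes singular level sets in the nonlocal denoising model up to dimension four. The proof rests on a pointwise inequality for the oscillation of the normal, valid for every closed embedded surface in the three-sphere.
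\end{abstract}

\tableofcontents

\section{Introduction}

Let $s\in(0,1)$ and $f\in L^2(\R^n)\cap L^\infty(\R^n)$. The nonlocal denoising problem consists in minimizing
\begin{equation}\label{denoising}
\mathcal F(u)\coloneqq\frac12\int_{\R^n}\int_{\R^n}\frac{|u(x)-u(y)|}{|x-y|^{n+s}}\,dx\,dy+\frac12\int_{\R^n}(u-f)^2\,dx .
\end{equation}
The super-level sets of the solution are almost minimizers of the fractional perimeter
\[
P_s(E)\coloneqq\int_E\int_{E^c}\frac{dx\,dy}{|x-y|^{n+s}}
\]
of Caffarelli, Roquejoffre and Savin \cite{CRS}. Novaga and Onoue \cite{NO} used the smoothness of these sets to obtain H\"older estimates for $u$ in the plane. What confined their argument to the plane was the possible presence of singular points. Singularities are modeled on cones which minimize $P_s$, so behind this restriction lies a central open question of the theory: in which dimensions is every minimizing, or every stable, nonlocal minimal cone a half-space?

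Savin and Valdinoci \cite{SV} proved that minimizing cones in $\R^2$ are flat for all $s$. In $\R^3$, stable cones were classified by Cabr\'e, Cinti and Serra \cite{CCS} for $s$ near $1$, by Tsiamis \cite{Ts} for $s$ near $0$, and very recently by Thompson \cite{Th} for all $s$. In dimensions $4\le n\le7$, flatness is known for $s$ in an unspecified neighborhood of $1$, where the problem is a perturbation of the classical one. This is due to Caffarelli and Valdinoci \cite{CV} for minimizers, and to \cite{CDSV,DSTV} for stable cones. In the opposite direction, singular minimizing cones exist in $\R^7$ for small $s$ \cite{DdPW,Pa} and in $\R^8$ for all $s$ \cite{NP,dPW}. The nonlocal Lawson cones are unstable for $3\le n\le 6$ \cite{GQWZ}, which suggests that no singularity occurs in these dimensions. For general cones, however, none of these works goes beyond dimension three unless $s$ is close to $1$. In particular, it is shown in \cite{Th} that the estimates of that paper fail to give a conclusion as soon as $n\ge4$.

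We settle the four-dimensional problem for all orders up to $\frac23$. The terminology is recalled in Section \ref{secNotation}.

\begin{theorem}\label{mainTheorem}
Let $0<s\le\frac23$ and let $E\subset\R^4$ be a stable $s$-minimal cone such that $\partial E\setminus\{0\}$ is smooth. Then $E$ is a half-space.
\end{theorem}

No assumption is made on the symmetry, topology or density of the cone. Through the general regularity theory, Theorem \ref{mainTheorem} has the following consequences.

\begin{corollary}\label{mainCorollary}
Let $0<s\le\frac23$ and $n\ge2$.
\begin{itemize}
\item[(i)] If $E$ minimizes $P_s$ in an open set $U\subset\R^n$, then $\partial E\cap U$ is smooth outside a relatively closed set. This set is empty if $n\le4$ and has Hausdorff dimension at most $n-5$ otherwise.
\item[(ii)] If the subgraph of $v:\R^4\to\R$ minimizes $P_s$ in $\R^5$, then $v$ is affine.
\item[(iii)] If $n\le4$ and $u$ minimizes \eqref{denoising}, then $\partial\{u>\lambda\}$ is of class $C^{1,\alpha}$, for some $\alpha>0$, for every $\lambda>0$. The same holds for $\partial\{u<-\lambda\}$.
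\end{itemize}
\end{corollary}

We do not reach the whole interval $s\in(0,1)$. The values between $\frac23$ and the neighborhood of $1$ covered by \cite{CV,CDSV} remain open. The number $\frac23$ comes from our estimates, and we do not expect it to be a threshold for the problem.

The classical proof of flatness relies on the Simons inequality, which has no known counterpart with a usable sign for fixed $s$. We start instead, as in \cite{Ts,Th}, from the stability inequality on the link $\Sigma=\partial E\cap\Sph^3$, tested with a function $\psi=1-N\cdot\nu$. Here $\nu$ is the unit normal and $N$ is a constant vector. These test functions were introduced by Tsiamis. From Thompson we also take a lower bound for the area of $\Sigma$, and the idea of comparing integrals over $\Sigma$ with their value on an equator. Stability bounds the oscillation of $\nu$ from above in terms of $\psi$, and the difficulty is to find a larger bound from below.

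In \cite{Th} the lower bound is a Poincar\'e inequality for $\nu$. We replace it by an inequality which holds at each point $x\in\Sigma$, and which exploits the fact that $\Sigma$ is a boundary. In polar coordinates centered at $x$, we split $\nu(x)\cdot\nu(y)$ into an angular and a radial part. By the divergence theorem, the integrals of both parts are determined by one function $w:(-1,1)\to[0,2]$, which measures how far $E$ is from its tangent half-space on each distance sphere. If $N$ is the integral of $\nu$ divided by the area of an equator, rather than by the area of $\Sigma$, then $\psi(x)$ is a linear functional of $w$ as well. The estimate thus reduces to an elementary minimization in one variable.

The paper is arranged as follows. Section \ref{secNotation} contains the definitions. In Section \ref{secStability} we recall the stability inequality on the link, and in Sections \ref{secKernels} and \ref{secIntegral} we estimate its two kernels. Section \ref{secReduction} carries out the reduction to one variable. The pointwise inequality is proved in Section \ref{secPointwise}, Theorem \ref{mainTheorem} in Section \ref{secProof}, and Corollary \ref{mainCorollary} in Section \ref{secRegularity}.

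\section{Notation}\label{secNotation}

Sets which differ by a null set are identified, and $\partial E$ is the set of points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure. For a bounded open set $V\subset\R^n$ we write
\[
P_s(E;V)\coloneqq\frac12\iint_{\R^{2n}\setminus(V^c\times V^c)}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{n+s}}\,dx\,dy .
\]
A set $E$ \emph{minimizes $P_s$ in $U$} if, for every open $V\Subset U$, the quantity $P_s(E;V)$ is finite and does not exceed $P_s(F;V)$ for any $F$ which agrees with $E$ outside $V$. A \emph{cone} is a set $E$ with $0\in\partial E$ and $\lambda E=E$ for all $\lambda>0$.

\begin{definition}
A set $E$ of locally finite $s$-perimeter is \emph{$s$-minimal} if, for every ball $B$ and every $X\in C_c^\infty(B;\R^n)$, the function $\varepsilon\mapsto P_s((\mathrm{id}+\varepsilon X)(E);B)$ has zero derivative at $\varepsilon=0$. It is \emph{stable} if, in addition, the second derivative at $\varepsilon=0$ is non-negative.
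\end{definition}

Minimizing cones are clearly $s$-minimal and stable.

Throughout, $\Omega\subset\Sph^3$ is an open set with smooth non-empty boundary $\Sigma$, and $\nu:\Sigma\to\R^4$ is its outer unit normal in $\Sph^3$. In the application $\Omega=E\cap\Sph^3$. We let $\sigma$ be the restriction of $\frac1{4\pi}\cH^2$ to $\Sigma$, so that an equator has measure one, and we set
\begin{equation}\label{defPsi}
\Theta\coloneqq\sigma(\Sigma),\qquad N\coloneqq\int_\Sigma\nu\,d\sigma,\qquad \psi(x)\coloneqq1-N\cdot\nu(x).
\end{equation}
For $x,y\in\Sigma$ we abbreviate
\[
t\coloneqq x\cdot y,\qquad c\coloneqq\nu(x)\cdot\nu(y).
\]
The symbol $\iint$ without a domain denotes integration over $\Sigma\times\Sigma$ with respect to $\sigma\otimes\sigma$.

Next, let $m\coloneqq2+\frac s2$ and $\gamma\coloneqq1-\frac s2$. For $t\in[-1,1)$ we define
\begin{equation}\label{defKernels}
k(t)\coloneqq(2+s)\int_0^\infty\frac{r^2\,dr}{(1-2rt+r^2)^{m}},\qquad
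h(t)\coloneqq\frac{2+s}2\int_0^\infty\frac{(r-r^{s/2})^2\,dr}{(1-2rt+r^2)^{m}} .
\end{equation}
We shall compare these kernels with
\begin{equation}\label{defKappa}
\kappa(t)\coloneqq\frac{1+t}{1-t},
\end{equation}
by means of the quantities
\begin{equation}\label{defConstants}
a\coloneqq\int_0^{\pi/2}\sin^s\theta\,d\theta-1>0,\qquad \mu\coloneqq\frac14-\frac{9s}{40},\qquad \eta\coloneqq(h-a)_+ .
\end{equation}
As usual $g_\pm\coloneqq\max\{\pm g,0\}$, and $\Gamma$ and $\mathrm B$ are Euler's Gamma and Beta functions.

\section{Preliminary results}

\subsection{The stability inequality on the link}\label{secStability}

For $\varphi\in C^\infty(\Sigma)$, set
\[
\cJ\varphi(x)\coloneqq\mathrm{p.v.}\int_\Sigma\big(\varphi(y)-\varphi(x)\big)\,k(t)\,d\sigma(y)+\varphi(x)\int_\Sigma(1-c)\,k(t)\,d\sigma(y).
\]
Up to a positive factor, this is the Jacobi operator of the cone acting on functions of degree zero. It is symmetric in $L^2(\sigma)$. The next statement collects all that we need to know about stable cones.

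\begin{theorem}[\cite{Ts,Th}]\label{thmKnown}
Let $s\in(0,1)$ and let $E\subset\R^4$ be a stable $s$-minimal cone with $\partial E\setminus\{0\}$ smooth. Then:
\begin{itemize}
\item[(a)] $\cJ\nu=0$, component by component;
\item[(b)] $\displaystyle\int_\Sigma\varphi\,\cJ\varphi\,d\sigma\le\iint h(t)\,\varphi(x)\varphi(y)$ for every $\varphi\in C^\infty(\Sigma)$;
\item[(c)] $\Theta\ge1$.
\end{itemize}
\end{theorem}

Part (a) expresses translation invariance; see \cite[(2.2)]{Th}. Part (b) is \cite[Proposition 2.10]{Ts}, also proved in \cite[Theorem 2.1]{Th}. It comes from inserting cut-offs of $|x|^{-\gamma}\varphi(x/|x|)$ in the second variation, as in \cite{DdPW,CCS}. The kernels denoted by $k$ and $K$ in \cite{Th} are our $k/(2+s)$ and $2h/(2+s)$. The right-hand side of (b) is finite because $h(t)\le C(1-t)^{-(1+s)/2}$. Part (c) is \cite[Theorem 1.2]{Th}.

\begin{corollary}\label{corStability}
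Under the assumptions of Theorem \ref{thmKnown},
\begin{equation}\label{stability}
\iint(1-c)\,k(t)\le\iint h(t)\,\psi(x)\psi(y).
\end{equation}
\end{corollary}

\begin{proof}
By (a) we have $\cJ\psi=\cJ1$. The symmetry of $\cJ$ then gives
\[
\int_\Sigma\psi\,\cJ\psi\,d\sigma=\int_\Sigma\psi\,\cJ1\,d\sigma=\int_\Sigma\cJ\psi\,d\sigma=\int_\Sigma\cJ1\,d\sigma=\iint(1-c)\,k(t),
\]
and we apply (b).
\end{proof}

\subsection{Pointwise bounds for the kernels}\label{secKernels}

The substitution $r\mapsto1/r$ shows that the numerator $r^2$ in the definition of $k$ may be replaced by $r^s$. Hence
\begin{equation}\label{kStar}
h=k-k_*,\qquad\text{where}\quad k_*(t)\coloneqq(2+s)\int_0^\infty\frac{r^{1+s/2}\,dr}{(1-2rt+r^2)^m}.
\end{equation}
At $t=0$ these are Beta integrals, and we find
\begin{equation}\label{valuesAtZero}
k(0)=1+a,\qquad k'(0)=2,\qquad k_*(0)=\frac{\Gamma(1+\frac s4)^2}{\Gamma(1+\frac s2)} .
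\end{equation}
We shall use twice the following consequence of the product formula for $\Gamma$:
\begin{equation}\label{product}
\frac{\Gamma(\alpha)^2}{\Gamma(\alpha+\beta)\Gamma(\alpha-\beta)}=\prod_{i=0}^\infty\Big(1-\frac{\beta^2}{(\alpha+i)^2}\Big),\qquad 0\le\beta<\alpha .
\end{equation}

\begin{lemma}\label{lemKernels}
Let $0<s\le\frac23$. Then
\begin{equation}\label{kernelBounds}
k\ge a+\kappa\qquad\text{and}\qquad h\le a+\mu\kappa\qquad\text{on }[-1,1).
\end{equation}
In particular $0\le\eta\le\mu\kappa$.
\end{lemma}

\begin{proof}
Let $\xi\coloneqq(1+t)/2\in[0,1)$. Then $\kappa=\sum_{j\ge1}\xi^j$ and $1-2rt+r^2=(1+r)^2-4r\xi$. The binomial series gives $k=\sum_{j\ge0}k_j\xi^j$ with
\[
k_j=(2+s)\,\frac{4^j\,\Gamma(m+j)}{j!\,\Gamma(m)}\,\mathrm B(j+3,\,j+1+s),
\]
so that
\begin{equation}\label{recursion}
k_0=\frac2{(1+s)(3+s)},\qquad\frac{k_{j+1}}{k_j}=\frac{(j+3)(j+1+s)}{(j+1)(j+\frac{5+s}2)}\ge1 .
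\end{equation}
Thus $(1-\xi)k$ is a power series in $\xi$ with non-negative coefficients. It follows that $(1-t)k(t)$ is convex and lies above its tangent line at $t=0$. By \eqref{valuesAtZero} this means $(1-t)k(t)\ge(1+a)(1-t)+2t$, which is the first inequality in \eqref{kernelBounds}.

The coefficients of $k_*$ are obtained from those of $k$ by replacing the Beta factor with $\mathrm B(j+m,j+m)$. Since $3=m+\gamma$ and $1+s=m-\gamma$, formulas \eqref{kStar} and \eqref{product} give $h=\sum_{j\ge0}h_j\xi^j$ with
\[
h_j=k_j\Big[1-\prod_{i\ge j}\Big(1-\frac{\gamma^2}{(i+m)^2}\Big)\Big].
\]
Set $\pi_i\coloneqq1-\gamma^2/(i+2)$. As $1-\gamma^2\le s$, we have $(i+2)(i+3-\gamma^2)\le(i+m)^2$, and therefore
\[
\frac{\pi_i}{\pi_{i+1}}=1-\frac{\gamma^2}{(i+2)(i+3-\gamma^2)}\le1-\frac{\gamma^2}{(i+m)^2}.
\]
The infinite product is then at least $\pi_j$, whence
\[
h_j\le d_j\coloneqq\frac{\gamma^2k_j}{j+2}.
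\]
From \eqref{recursion} we compute
\[
d_0=\frac{(2-s)^2}{4(1+s)(3+s)},\qquad d_1=\frac{(2-s)^2}{(3+s)(5+s)},\qquad d_2=\frac{3(2-s)^2(2+s)}{(3+s)(5+s)(7+s)}\le\frac{3(2-s)^2}{10(5+s)} .
\]

The ratio
\[
\frac{d_{j+1}}{d_j}=\frac{(j+2)(j+1+s)}{(j+1)(j+\frac{5+s}2)}
\]
increases with $s$. At $s=\frac23$ it equals $\frac{88}{87}$ for $j=2$ and is at most $1$ for $j\ge3$. Consequently
\begin{equation}\label{highCoefficients}
d_j\le\frac{88}{87}\cdot\frac{3(2-s)^2}{10(5+s)}\le\mu\qquad\text{for }j\ge2 .
\end{equation}
For the last inequality, note that its left-hand side is convex in $s$ and that $\mu$ is affine. It is enough to check $s=0$ and $s=\frac23$, where the left-hand side is less than $0.243$ and $0.096$, while $\mu=\frac14$ and $\mu=\frac1{10}$. Similarly $d_1$ is convex in $s$, with endpoint values $\frac4{15}$ and $\frac{16}{187}$, so that $d_1\le\mu+\frac1{60}$. Finally,
\[
a=\int_0^1\frac{r^s-r}{\sqrt{1-r^2}}\,dr\ge\frac{1-s}{2(1+s)},\qquad\text{hence}\qquad a-d_0\ge\frac{2-3s^2}{4(1+s)(3+s)}\ge\frac3{110}>\frac1{60}.
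\]
Thus $d_0+d_1\xi\le a+\mu\xi$. Together with \eqref{highCoefficients}, this proves the second inequality in \eqref{kernelBounds}.
\end{proof}

\subsection{An integral bound for the kernel $\eta$}\label{secIntegral}

If $\Sigma$ is an equator and $x\in\Sigma$, then $\int_\Sigma\eta(t)\,d\sigma(y)=\frac12\int_{-1}^1\eta\,dt$. We now estimate this number.

\begin{lemma}\label{lemIntegral}
Let $0<s\le\frac23$. Then
\[
\overline\eta\coloneqq\frac12\int_{-1}^1\eta(t)\,dt\le\frac12+0.44\,s^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{valuesAtZero} and \eqref{product},
\[
0\le h(0)-a=1-k_*(0)\le\frac{s^2}{16}\cdot\frac{\pi^2}6 .
\]
The function $\eta$ is convex, and $\eta(-1)=0$ by Lemma \ref{lemKernels}. Hence
\begin{equation}\label{negativePart}
\int_{-1}^0\eta\,dt\le\frac{\eta(0)}2\le0.052\,s^2 .
\end{equation}

Since $h$ is increasing, $\eta=h-a$ on $[0,1)$. Integrating \eqref{defKernels} first in $t$ and using the symmetry $r\mapsto1/r$, we get
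\[
\int_0^1h\,dt=\int_0^1\big(r+r^{s-1}-2r^{s/2}\big)\Big[(1-r)^{-2-s}-(1+r^2)^{-1-s/2}\Big]dr\eqqcolon I_1-I_2 .
\]
The first factor vanishes to second order at $r=1$. Therefore the identity
\[
\int_0^1\big(r+r^{s-1}-2r^{s/2}\big)(1-r)^{\alpha-1}dr=\Gamma(\alpha)\Big[\frac1{\Gamma(2+\alpha)}+\frac{\Gamma(s)}{\Gamma(s+\alpha)}-\frac{2\,\Gamma(1+\frac s2)}{\Gamma(1+\frac s2+\alpha)}\Big]
\]
extends analytically from $\operatorname{Re}\alpha>0$ to $\operatorname{Re}\alpha>-2$. At $\alpha=-1-s$ it gives
\[
I_1=\frac1{s(1+s)}+\frac{G(s)}{1+s},\qquad G(s)\coloneqq\frac{\Gamma(1-s)\,\Gamma(1+\frac s2)}{\Gamma(1-\frac s2)} .
\]
Using the symmetry again and then $r=\tan\theta$, we also have
\[
I_2=\int_0^\infty\frac{r-r^{s/2}}{(1+r^2)^{1+s/2}}\,dr=\frac1s-\int_0^{\pi/2}(\sin\theta\cos\theta)^{s/2}\,d\theta .
\]
Recalling the definition of $a$, we arrive at
\begin{equation}\label{positivePart}
\int_0^1\eta\,dt=1+\frac{G(s)-1}{1+s}-\Delta(s),\qquad\Delta(s)\coloneqq\frac12\int_0^{\pi/2}\big(\sin^{s/2}\theta-\cos^{s/2}\theta\big)^2d\theta .
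\end{equation}

The Taylor series of $\log\Gamma$ at $1$ yields
\[
\log G(s)=\sum_{j\ge2}\frac{\zeta(j)}j\Big(1+\frac{(-1)^j-1}{2^j}\Big)s^j,
\]
where $\zeta$ is the Riemann zeta function. All the coefficients are positive, so $(G(s)-1)/s^2$ is convex on $[0,1)$. Its value at $0$ is $\pi^2/12<1$, and
\[
G(\tfrac23)=\frac{\Gamma(\frac13)^3}{2\sqrt3\,\pi}=1.7666\ldots<1.767 .
\]
The inequality $(G(s)-1)/s^2\le1.036\,(1+s)$ thus holds at both ends of $[0,\frac23]$, and by convexity it holds in between.

For $\alpha,\beta\in(0,1)$, the quantity $|\alpha^{s/2}-\beta^{s/2}|/s=\frac12\big|\int_\beta^\alpha r^{s/2-1}dr\big|$ is non-increasing in $s$. The same is then true of $\Delta(s)/s^2$. Since
\[
\Delta(\tfrac23)=\frac{\sqrt\pi\,\Gamma(\frac56)-\Gamma(\frac23)^2}{2\,\Gamma(\frac43)}=0.0935\ldots,
\]
we obtain $\Delta(s)\ge0.21\,s^2$. Inserting these bounds in \eqref{positivePart} and adding \eqref{negativePart}, we conclude that
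\[
2\overline\eta\le1+(1.036-0.21+0.052)\,s^2\le1+0.88\,s^2 .\qedhere
\]
\end{proof}

\subsection{Reduction to one variable}\label{secReduction}

Here $\Omega\subset\Sph^3$ is any open set with smooth boundary $\Sigma$, and $x\in\Sigma$ is fixed. Let $\Sph^2$ be the unit sphere of $x^\perp$. Every $y\in\Sph^3\setminus\{\pm x\}$ can be written as
\[
y=\cos\theta\,x+\sin\theta\,\omega,\qquad\theta\in(0,\pi),\quad\omega\in\Sph^2,\qquad t=\cos\theta .
\]
We introduce
\[
e_\theta\coloneqq-\sin\theta\,x+\cos\theta\,\omega,\qquad p\coloneqq\omega\cdot\nu(x),\qquad Y\coloneqq\nu(x)-p\,\omega .
\]
The vectors $e_\theta$ and $Y$ are orthogonal to each other and tangent to $\Sph^3$ at $y$, and $|Y|^2=1-p^2$. For $y\in\Sigma\setminus\{\pm x\}$ we define the angular and radial parts
\[
\tau\coloneqq Y\cdot\nu(y),\qquad\rho\coloneqq-p\,e_\theta\cdot\nu(y)=\frac{(y\cdot\nu(x))\,(x\cdot\nu(y))}{1-t^2}.
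\]
We have $\omega=\sin\theta\,y+\cos\theta\,e_\theta$ and $y\cdot\nu(y)=0$. Moreover $Y\pm p\,e_\theta$ are unit vectors. Hence
\begin{equation}\label{splitting}
c=\tau-t\rho,\qquad|\tau|+|\rho|\le1 .
\end{equation}
The field $Y-p\,e_\theta$ is the image of $\nu(x)$ under the reflection which exchanges $x$ and $y$. Reflected fields of this kind appear in H\'elein's calibration proof of the isoperimetric inequality \cite{He}.

Let $H\coloneqq\{y\in\Sph^3: y\cdot\nu(x)<0\}$ be the hemisphere tangent to $\Omega$ at $x$, and set
\begin{equation}\label{defW}
w(t)\coloneqq\frac1\pi\int_{\Sph^2}\chi_{\Omega\triangle H}\big(t\,x+\sqrt{1-t^2}\,\omega\big)\,|p|\,d\cH^2(\omega),\qquad t\in(-1,1).
\end{equation}

\begin{lemma}\label{lemReduction}
We have $0\le w\le2$, and $w(t)\to0$ as $t\to1$. For every bounded Borel function $g$, and every $J\in C^1([-1,1])$ with $J(-1)=0$,
\begin{align}
\int_\Sigma g(t)\,\tau\,d\sigma(y)&=\frac12\int_{-1}^1g\,(1-w)\,dt,\label{angular}\\
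\int_\Sigma\frac{4J(t)}{1-t^2}\,\rho\,d\sigma(y)&=\int_{-1}^1J'\,w\,dt.\label{radial}
\end{align}
Moreover,
\begin{equation}\label{psiFormula}
\psi(x)=\frac34\int_{-1}^1(1-t^2)\,w\,dt\in[0,2].
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $w$ follow from $\int_{\Sph^2}|p|\,d\cH^2=2\pi$. Since $\Sigma$ is smooth, $|p|\le C\theta$ on $\Omega\triangle H$ near $x$, and so $w(t)\to0$ as $t\to1$. Observe also that $(\chi_\Omega-\chi_H)\,p=\chi_{\Omega\triangle H}\,|p|$, which gives
\begin{equation}\label{moment}
\int_{\Sph^2}\chi_\Omega\,p\,d\cH^2=-\pi(1-w).
\end{equation}

Assume first that $g$ and $J$ are of class $C^1$ with compact support in $(-1,1)$. The volume element of $\Sph^3$ is $\sin^2\theta\,d\theta\,d\cH^2(\omega)$. The field $Y$ is the gradient of $p$ on $\Sph^2$, where $\Delta p=-2p$. Therefore
\[
\diver_{\Sph^3}\big(g(t)\,Y\big)=-\frac{2p\,g(t)}{\sin\theta},\qquad
\diver_{\Sph^3}\Big(-\frac{4J(t)}{\sin^2\theta}\,p\,e_\theta\Big)=\frac{4p\,J'(t)}{\sin\theta}.
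\]
We integrate over $\Omega$, divide by $4\pi$ and use \eqref{moment}. The first identity gives \eqref{angular}. The second shows that the left-hand side of \eqref{radial} equals $-\int_{-1}^1J'(1-w)\,dt=\int_{-1}^1J'w\,dt$.

Formula \eqref{angular} now says that two finite signed measures on $(-1,1)$ coincide, so it extends to bounded Borel functions. For a general $J$, apply \eqref{radial} to $J\phi_\varepsilon$. Here $\phi_\varepsilon\in C_c^1(-1,1)$ takes values in $[0,1]$, equals one on $[-1+\varepsilon,1-\varepsilon]$, and satisfies $|\phi_\varepsilon'|\le C/\varepsilon$. The function $J\rho/(1-t^2)$ is bounded on $\Sigma$, because $J(-1)=0$ and $|\rho|\le C(1-t)$. Also $\int J\phi_\varepsilon'\,w\,dt\to0$, because $Jw$ tends to zero at both endpoints. Letting $\varepsilon\to0$ we obtain \eqref{radial}.

Finally, by \eqref{splitting} and the two formulas with $g=1$ and $J=t(1-t^2)/4$,
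\[
\psi(x)=1-\int_\Sigma(\tau-t\rho)\,d\sigma(y)=\int_{-1}^1\Big(\frac12+\frac{1-3t^2}4\Big)w\,dt,
\]
which is \eqref{psiFormula}.
\end{proof}

\section{Flatness of stable cones}

\subsection{A pointwise inequality for surfaces in the sphere}\label{secPointwise}

We first solve the one-dimensional problem to which Lemma \ref{lemReduction} will lead. Recall that $\mu=\frac14-\frac{9s}{40}$.

\begin{lemma}\label{lemOneDim}
Let $0\le s\le\frac23$ and let $w:(-1,1)\to[0,2]$ be measurable. Set
\[
\ell\coloneqq\frac34\int_{-1}^1(1-t^2)\,w\,dt,\qquad J(t)\coloneqq\frac14(1+t)^2\,(1+t-\mu\ell^2).
\]
Then
\begin{equation}\label{oneDim}
\int_{-1}^1\big[J'w+\kappa\,(w-1)_+\big]\,dt\ge\Big(\frac12+\frac{3s}{10}\Big)\ell^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $\ell=0$, then $w=0$ almost everywhere and there is nothing to prove. Otherwise we put
\[
b\coloneqq\frac32\,\ell\in(0,3],\qquad\varepsilon\coloneqq\frac{4\mu}{27},\qquad\beta\coloneqq b+\frac{\mu\ell^2}3=b\,(1+\varepsilon b),\qquad g\coloneqq J'-\frac34\,b\,(1-t^2).
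\]
We write $w=\min\{w,1\}+(w-1)_+$, where both summands lie in $[0,1]$. The left-hand side $L$ of \eqref{oneDim} then satisfies
\begin{equation}\label{bathtub}
L=b\ell+\int_{-1}^1\big[g\min\{w,1\}+(g+\kappa)(w-1)_+\big]dt\ge b\ell-\int_{-1}^1g_-\,dt-\int_{-1}^1(g+\kappa)_-\,dt .
\end{equation}

In the variable $z\coloneqq1+t\in(0,2)$ we have
\[
g=\frac{d}{dz}\,\frac{(1+b)z^3-3\beta z^2}4,\qquad\kappa=\frac z{2-z}.
\]
Both $g/z$ and $(g+\kappa)/z$ are increasing. So each of $g$ and $g+\kappa$ is negative exactly on an interval starting at $z=0$, possibly empty. The integral of its negative part is thus minus the infimum of its primitive vanishing at $z=0$. We also have
\[
\int_0^z\frac{r\,dr}{2-r}\ge\frac{z^2}8+\frac{z^3}4\qquad\text{for }0\le z<2 .
\]
Indeed, the difference of the two sides has derivative $\frac{z(3z-2)(z-1)}{4(2-z)}$, vanishes at $z=0$, and equals $2\log2-\frac{11}8>0$ at $z=1$. For $A>0$, the minimum of $\frac14(Az^3-3Bz^2)$ over $z\ge0$ is $-B_+^3/A^2$. It follows that
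\[
\int_{-1}^1g_-\,dt\le\frac{\beta^3}{(1+b)^2},\qquad\int_{-1}^1(g+\kappa)_-\,dt\le\frac{(\beta-\frac16)_+^3}{(2+b)^2}.
\]
Hence \eqref{bathtub} gives
\begin{equation}\label{reductionF}
L\ge\Big[\frac32-\frac94\,(F_1+F_2)\Big]\ell^2,
\end{equation}
where
\[
F_1\coloneqq\frac b{(1+b)^2}\,(1+\varepsilon b)^3,\qquad F_2\coloneqq\frac b{(2+b)^2}\Big(1+\varepsilon b-\frac1{6b}\Big)_+^3 .
\]
For fixed $b$, the sum $F_1+F_2$ is convex in $\varepsilon$, and $\varepsilon$ is affine in $s$. It is therefore enough to show that the bracket in \eqref{reductionF} is at least $\frac12$ when $s=0$, and at least $\frac7{10}$ when $s=\frac23$.

\medskip
\textit{Case 1}: $s=0$, so that $\varepsilon=\frac1{27}$. We need $F_1+F_2\le\frac49$. By convexity $(1+\frac b{27})^3\le1+\frac b8$ on $[0,3]$. Moreover
\[
\frac27(1+b)^2-b\Big(1+\frac b8\Big)=\frac{(4-3b)^2}{56}\ge0 .
\]
Thus $F_1\le\frac27$. Also $F_2\le\frac18(\frac{19}{18})^3<0.148$, and the sum is less than $0.434<\frac49$.

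\medskip
\textit{Case 2}: $s=\frac23$, so that $\varepsilon=\frac2{135}$. We need $F_1+F_2\le\frac{16}{45}$. On $(0,3]$ we have $1+\varepsilon b-\frac1{6b}<1$. Wherever $F_2>0$, differentiation in $b$ therefore gives
\[
\frac{F_2'}{F_2}\ge\frac{2-b}{b(2+b)}+3\Big(\varepsilon+\frac1{6b^2}\Big)\ge-\frac1{15}+\frac1{10}>0 .
\]
On $[1.4,3]$ we have
\[
\frac{F_1'}{F_1}\le\frac{1-b}{b(1+b)}+3\varepsilon\le-\frac1{10}+\frac2{45}<0 .
\]
So $F_2$ is non-decreasing on $(0,3]$ and $F_1$ is decreasing on $[1.4,3]$. The following values of these two functions are rational numbers, rounded upwards:
\[
\begin{array}{c|cccccc}
b&1.4&1.6&1.75&1.95&2.25&3\\ \hline
F_1&0.2585&0.2540&0.2499&0.2441&0.2351&0.2137\\
F_2&0.0888&0.0960&0.1004&0.1050&0.1100&0.1161
\end{array}
\]
For $b\le1.4$ we have $F_1\le\frac14(1+1.4\,\varepsilon)^3<0.2659$, and hence $F_1+F_2<0.3547$. Between two consecutive points of the table, we bound $F_1$ by its value on the left and $F_2$ by its value on the right. The five resulting sums are
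\[
0.3545,\quad0.3544,\quad0.3549,\quad0.3541,\quad0.3512 .
\]
All of them are less than $0.355<\frac{16}{45}$.
\end{proof}

We can now prove the geometric inequality. It involves neither the minimal surface equation nor stability.

\begin{proposition}\label{propPointwise}
Let $0<s\le\frac23$ and let $\Omega\subset\Sph^3$ be an open set with smooth boundary $\Sigma$. Then, for every $x\in\Sigma$,
\begin{equation}\label{pointwise}
\int_\Sigma(1-c)\,\kappa(t)\,d\sigma(y)\ge\psi(x)^2\Big(\int_\Sigma\eta(t)\,d\sigma(y)+\frac s{150}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$, let $w$ be given by \eqref{defW}, and set $\ell\coloneqq\psi(x)$. By \eqref{psiFormula}, this is the number $\ell$ of Lemma \ref{lemOneDim}, and $\mu\ell^2\le1$. For $M>0$ let $\eta_M\coloneqq\min\{\eta,M\}$. Lemma \ref{lemKernels} gives
\begin{equation}\label{positiveWeight}
\kappa-\ell^2\eta_M\ge(1-\mu\ell^2)\,\kappa\ge0 .
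\end{equation}
Define $S(t)\coloneqq1$ if $w(t)\le1$, and $S(t)\coloneqq-1$ otherwise. From \eqref{splitting} and \eqref{positiveWeight} we deduce that, on $\Sigma\setminus\{\pm x\}$,
\begin{align*}
(1-c)\kappa-\ell^2\eta_M&=(\kappa-\ell^2\eta_M)-\kappa\tau+t\kappa\rho\\
&\ge(\kappa-\ell^2\eta_M)\big(S\tau+|\rho|\big)-\kappa\tau+t\kappa\rho\\
&\ge\big[(S-1)\kappa-\ell^2S\,\eta_M\big]\,\tau+(1+t-\mu\ell^2)\,\kappa\,\rho .
\end{align*}
The coefficient of $\tau$ is a bounded Borel function of $t$, because $S=1$ near $t=1$. The coefficient of $\rho$ is $4J/(1-t^2)$, with $J$ as in Lemma \ref{lemOneDim}. We may thus integrate by means of \eqref{angular} and \eqref{radial}. Since
\[
\tfrac12(S-1)(1-w)=(w-1)_+\qquad\text{and}\qquad S\,(1-w)=|1-w|\le1,
\]
we obtain
\[
\int_\Sigma\big[(1-c)\kappa-\ell^2\eta_M\big]\,d\sigma(y)\ge\int_{-1}^1\big[J'w+\kappa\,(w-1)_+\big]\,dt-\ell^2\,\overline\eta .
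\]
By Lemmas \ref{lemOneDim} and \ref{lemIntegral}, the right-hand side is at least
\[
\Big(\frac{3s}{10}-0.44\,s^2\Big)\ell^2\ge\frac s{150}\,\ell^2 .
\]
We conclude by letting $M\to\infty$.
\end{proof}

\subsection{Proof of the main result}\label{secProof}

It remains to combine Proposition \ref{propPointwise} with the stability inequality. The constant $a$ appears in the bounds for both kernels, and the lower bound on the area allows us to cancel it.

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
Let $\Omega=E\cap\Sph^3$. By \eqref{psiFormula} we have $\psi\ge0$, and so
\[
0\le\int_\Sigma\psi\,d\sigma=\Theta-|N|^2 .
\]
Since $\Theta\ge1$ by Theorem \ref{thmKnown}(c), it follows that $1+|N|^2\le2\Theta$. Therefore
\begin{equation}\label{constantPart}
\iint\psi(x)\psi(y)=\big(\Theta-|N|^2\big)^2\le\Theta^2-|N|^2=\iint(1-c).
\end{equation}
We now use, in order, Lemma \ref{lemKernels}, Corollary \ref{corStability}, and the inequalities $h\le a+\eta$ and $\psi\ge0$:
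\[
\iint(1-c)\,\big(a+\kappa(t)\big)\le\iint(1-c)\,k(t)\le\iint h(t)\,\psi(x)\psi(y)\le\iint\big(a+\eta(t)\big)\,\psi(x)\psi(y).
\]
As $a>0$, inequality \eqref{constantPart} lets us remove $a$ from both ends. Since $\eta\ge0$ and $2\psi(x)\psi(y)\le\psi(x)^2+\psi(y)^2$, we are left with
\[
\iint(1-c)\,\kappa(t)\le\iint\eta(t)\,\psi(x)^2<\infty .
\]
On the other hand, integrating \eqref{pointwise} with respect to $x$ gives
\[
\iint(1-c)\,\kappa(t)\ge\iint\eta(t)\,\psi(x)^2+\frac s{150}\int_\Sigma\psi^2\,d\sigma .
\]
Hence $\psi\equiv0$ on $\Sigma$. Choose any $x\in\Sigma$. By \eqref{psiFormula}, the corresponding function $w$ vanishes almost everywhere. By \eqref{defW}, the set $\Omega$ then coincides with the hemisphere $H$ up to a null set. Thus $E$ is a half-space.
\end{proof}

\subsection{Regularity of minimizers}\label{secRegularity}

We finally recall how the classification of cones enters the regularity theory.

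\begin{theorem}[\cite{CRS,BFV,FV,CG,FFMMM}]\label{thmGeneral}
Let $s\in(0,1)$ and $d\ge2$. Assume that half-spaces are the only minimizing cones in $\R^j$ for $2\le j\le d$. Then:
\begin{itemize}
\item[(a)] The boundary of a minimizer of $P_s$ in an open subset of $\R^n$ is smooth there, outside a relatively closed set. This set is empty if $n\le d$ and has Hausdorff dimension at most $n-d-1$ otherwise. Minimizing cones in $\R^{d+1}$ are smooth away from the origin.
\item[(b)] If the subgraph of $v:\R^d\to\R$ minimizes $P_s$ in $\R^{d+1}$, then $v$ is affine.
\item[(c)] Let $2\le n\le d$ and $\Lambda\ge0$. If $E\subset\R^n$ is bounded and $P_s(E)\le P_s(F)+\Lambda|E\triangle F|$ for all bounded $F$, then $\partial E$ is of class $C^{1,\alpha}$ for some $\alpha>0$.
\end{itemize}
\end{theorem}

Part (a) combines the improvement of flatness and the dimension reduction of \cite{CRS} with the higher regularity of \cite{BFV}. Part (b) is due to Figalli and Valdinoci \cite{FV}. Part (c) holds because blow-ups of almost minimizers are minimizing cones, and flat almost minimal boundaries are of class $C^{1,\alpha}$; see \cite{CG} and \cite[Section 3]{FFMMM}.

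\begin{proof}[Proof of Corollary \ref{mainCorollary}]
By \cite{SV}, the assumption of Theorem \ref{thmGeneral} holds with $d=2$. Minimizing cones in $\R^3$ are then smooth away from the origin. Stable cones in $\R^3$ with this property are half-spaces by \cite[Theorem 1.1]{Th}, so the assumption holds with $d=3$. Hence minimizing cones in $\R^4$ are smooth away from the origin, and Theorem \ref{mainTheorem} shows that the assumption holds with $d=4$. This proves (i) and (ii).

Let now $u$ minimize \eqref{denoising} and let $\lambda>0$. By \cite[Sections 3.3 and 3.4]{NO}, the set $\{u>\lambda\}$ is bounded and minimizes $P_s(F)+\int_F(\lambda-f)\,dx$ among sets of finite measure. It therefore satisfies the hypothesis of Theorem \ref{thmGeneral}(c) with $\Lambda=\lambda+\|f\|_{L^\infty}$. Replacing $u$ and $f$ by $-u$ and $-f$ gives the statement for $\{u<-\lambda\}$, and (iii) follows.
\end{proof}

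\end{document}
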